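\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{out}{Outline}

\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\LM}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}

\begin{document}
\title{Homotopical intersection theory in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a homotopy theoretic condition which is necessary and sufficient for
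finitely many maps into a manifold of dimension at least five to be deformable
to maps with disjoint images. The only restriction on the maps is that they have
codimension at least two. The same data classify link maps up to concordance.
It follows that both problems depend only on the homotopy type of a closed
ambient manifold. We also obtain, for link maps in all codimensions $\ge 2$, an
analogue of Haefliger's exact sequence for links.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper reduces to homotopy theory the problem of pulling apart maps into a
manifold. The reduction holds as soon as the maps have codimension at least two,
with no metastable hypothesis and no hypothesis on fundamental groups. It uses
nothing about the ambient manifold except its homotopy type, so the resulting
condition is meaningful in any Poincar\'e duality space. An intersection theory
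with this feature was proposed by Klein and Williams \cite{KW}, who built one in
the metastable range.
\medskip

Let $N$ be a closed connected $n$-manifold and let
$$
f_i\colon P_i\to N, \qquad 1\le i\le r,
$$
be maps from finite complexes. The collection $f$ is a {\it link map} if the
images are pairwise disjoint. A {\it concordance} between two link maps is a
link map of the $P_i\times I$ in $N\times I$ which restricts to them at the
ends. We ask when $f$ is homotopic to a link map, and what the link maps are up
to concordance. The first question is the lifting problem
$$
\SelectTips{cm}{}
\xymatrix{
& A_1\amalg\dots\amalg A_r \ar[d]\\
P_1\amalg\dots\amalg P_r \ar[r]_-f\ar@{..>}[ur] & N
}
$$
in which the disjoint codimension zero submanifolds $A_i\subset N$ are
themselves among the unknowns.

Suppose $r=2$, the $P_i$ are manifolds of dimensions $p$ and $q$, and $f_2$ is
an embedding. Then the bordism invariant of Hatcher and Quinn \cite{HQ} settles
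the first question when $p+2q+3\le 2n$ \cite{KW}. For $q=n-2$ this allows only
$p\le 1$. Stable range descriptions of spaces of link maps are given in
\cite{GM} and \cite{KW3}, and manifold calculus supplies further invariants
\cite{Mun}. For link maps of spheres, the second question has been answered in
ranges of dimensions by Massey and Rolfsen \cite{MR}, Koschorke \cite{Kos}, and
Habegger and Kaiser \cite{HK}. In codimension two there are Kirk's invariants
\cite{Kirk}, the vanishing theorem of Bartels and Teichner \cite{BT}, and the
classification of link maps of two $2$-spheres in $S^4$ by Schneiderman and
Teichner \cite{ST}. We know of no earlier general answer to either question in
codimension two.
\medskip

Our method has three steps. The first is to replace the submanifolds $A_i$ by
arbitrary finite complexes $Y_i$ whose union is $N$ up to homotopy. The $Y_i$ are
not required to satisfy Poincar\'e duality. We only ask for a cohomology class
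on $Y_i$ which behaves like the dual of $P_i$.

The second step approximates the $Y_i$ by submanifolds, through maps $A_i\to Y_i$
which are about $n/2$-connected. This is done by trading handles. A descent
argument shows that the fundamental groups never obstruct it.

In the third step we lift $P_i\to Y_i$ to $A_i$. The stable range of an
$n/2$-connected map extends to about $n$, so this lifting problem is stable even
though the original problem is not, and the cohomology class of the first step
solves it. When $n$ is even the estimate misses codimension two by one
dimension. The obstruction which remains is removed using Clifford tori.
\medskip

To state the results we need a few definitions. A {\it star} $Y$ consists of
spaces $Y_0,\dots,Y_r$ and maps $Y_0\to Y_i$. Its {\it union} is the homotopy
colimit
$$
|Y| = Y_1\cup_{Y_0}\dots\cup_{Y_0}Y_r .
$$
A {\it decomposition} of $N$ is a star of finite complexes with an equivalence
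$|Y|\to N$. For $y\in Y_i$, let $\E_y$ be the family of spectra over $Y_i$ whose
fiber at $z$ is $\Sigma^\infty_+$ of the space of paths in $Y_i$ from $y$ to $z$.
Let $S^\tau$ be the tangent spherical fibration of $N$, with fiber $S^n$, and let
$\Gamma$ denote spectra of sections. Projection to $N$ and Poincar\'e duality
give a map to the sphere spectrum,
$$
\deg\colon \Gamma(Y_i,Y_0;S^\tau\wedge\E_y)\to\Sph .
$$
A {\it formal link map} consists of a decomposition $Y$, maps
$y\colon P_i\to Y_i$, and {\it Thom classes}
$$
\lambda(x)\in\Omega^\infty\Gamma(Y_i,Y_0;S^\tau\wedge\E_{y(x)}),
$$
depending continuously on $x\in P_i$, such that $\deg\lambda$ is homotopic to the
constant map $1$. Its {\it underlying maps} are the composites $P_i\to Y_i\to N$.

A link map determines a formal one. Take $Y_0$ to be the exterior of all the
components, $Y_i$ to be the exterior of the components other than the $i$-th, and
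$\lambda(x)$ to be the dual of the point $f_i(x)$.

\begin{bigthm}\label{main}
Assume $n\ge5$ and $\dim P_i\le n-2$ for all $i$. Then $f$ is homotopic to a
link map if and only if it underlies a formal link map.
\end{bigthm}

Call two formal link maps {\it equivalent} if they are joined by a chain of maps
of decompositions which respect $y$ and $\lambda$.

\begin{bigthm}\label{class}
Assume $\dim P_i\le n-2$ for all $i$. The function
$$
\{\text{link maps}\}/\text{concordance}\;\longrightarrow\;
\{\text{formal link maps}\}/\text{equivalence}
$$
is bijective if $n\ge5$, and injective if $n=4$.
\end{bigthm}

Both theorems will be proved for compact $N$, relative to a given link map in the
boundary.

\begin{bigcor}\label{invariance}
Let $g\colon N\to N'$ be a homotopy equivalence of closed manifolds of dimension
$n\ge5$, and assume $\dim P_i\le n-2$. Then $f$ is homotopic to a link map if and
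only if $gf$ is. Moreover, $g$ induces a bijection between the concordance
classes of link maps in $N$ and in $N'$.
\end{bigcor}

This holds although $g$ need not split along a hypersurface separating the
components \cite{Cap1}, and although configuration spaces are not homotopy
invariant \cite{LS}.

\subsection*{Linking}
Let $\LM^n_{p_1,\dots,p_r}$ be the set of concordance classes of link maps
$$
D^{p_1}\amalg\dots\amalg D^{p_r}\to D^n
$$
which agree on the boundary with the trivial link. It is a group under stacking.
Capping off gives link maps of spheres in $S^n$, for which concordance is the
same as link homotopy in codimension $\ge2$ \cite{BPT}.

Fix codimensions $c_i=n-p_i\ge2$. In \S\ref{s:universal} we construct a star $M$
of based spaces which depends only on $c_1,\dots,c_r$. Its union is contractible,
and there are fiber sequences
\begin{equation}\label{fibers}
Q\big(S^{c_i-1}\wedge(\Omega M_i)_+\big)\to M_0\to M_i ,
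\end{equation}
where $Q=\Omega^\infty\Sigma^\infty$. There is also a map
$M_0\to\prod_iQS^{c_i-1}$, and we write $\bar\pi_*(M_0)$ for the kernel of the
induced homomorphism. Let $w$ be the sum, with suitable signs, of the composites
$$
\pi_k(M_i)\cong\pi_{k-1}(\Omega M_i)\to\pi^{\rm st}_{k-1}(\Omega M_i)\subset
\pi^{\rm st}_{k-1}((\Omega M_i)_+)\to\pi_{k+c_i-2}(M_0).
$$

\begin{bigthm}\label{sequence}
Assume $n\ge5$ and $2\le p_i\le n-2$. Then there is an exact sequence of groups
\begin{multline*}
\bigoplus_i\pi_{p_i+1}(M_i)\overset{w}\to\bar\pi_{n-1}(M_0)\to
\LM^n_{p_1,\dots,p_r}\\
\to\bigoplus_i\pi_{p_i}(M_i)\overset{w}\to\bar\pi_{n-2}(M_0).
\end{multline*}
\end{bigthm}

Haefliger's classification of embedded links in codimension $\ge3$ \cite{Hae} has
the same shape, with a wedge of spheres in the role of $M_0$ and Whitehead
products in the role of $w$. If at most one $c_i$ equals $2$, then $M$ is
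characterized by \eqref{fibers} and the contractibility of its union, in the
sense of Proposition \ref{unique}. If all $c_i\ge3$, then $M$ is of finite type,
so that $\LM^n_{p_1,\dots,p_r}$ is finitely generated.

\subsection*{Additional remarks}
The Thom class of $P_1$ gives a null homotopy over $P_1\times Y_2$ of the stable
Euler class of the diagonal of $N$. Restricting to $P_1\times P_2$ shows that the
invariant of \cite[\S8]{KW} vanishes. A formal link map records more because its
coefficients involve paths in $Y_i$ and not just paths in $N$.

Handle trading goes back to Browder \cite{Br}. It was developed by Cappell
\cite{Cap2} for hypersurfaces whose fundamental group injects, which is far from
the case here. Finger moves and the tori they create are due to Casson
\cite{Cas}. The definition of $M$ as a colimit of finite objects is modelled on
Le Dimet's use of Vogel localization in link concordance \cite{LD}.

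We do not prove Theorem \ref{main} for $n=4$, and we do not compute the homotopy
groups of $M$.

\begin{out}
Section 2 fixes conventions, and Section 3 recalls how stable sections
desuspend. In Section 4 we define formal link maps in the relative case. Section
5 contains the homotopy theory behind handle trading, and Section 6 carries it
out in a manifold. Theorems \ref{main} and \ref{class} are proved in Sections 7
and 8. We construct $M$ in Section 9 and prove Theorem \ref{sequence} in Section
10.
\end{out}

\section{Language}

\subsection*{Spaces}
We work in the $\infty$-category of spaces. Thus diagrams commute up to specified
homotopies, and fibers, pushouts and colimits are homotopy invariant. We write
maps as pairs when convenient. A map is {\it $k$-connected} if its fibers are
$(k-1)$-connected. A space is {\it finite} if it is equivalent to a finite
complex.

If $(Y,Z)$ is a $(j-1)$-connected pair of finite connected spaces and $j\ge2$,
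then $Y$ is obtained from $Z$ by attaching finitely many cells of dimension
$\ge j$. Hence $\pi_j(Y,Z)$ is generated by finitely many $\pi_1Z$-orbits. By
{\it generators} of such a group we mean representatives of these orbits.

Manifolds are PL. This covers the smooth case as well.

\subsection*{Stars}
A star $Y$ is {\it finite} if its spaces are. It is {\it connected} if its spaces
are connected and the maps $Y_0\to Y_i$ are $1$-connected.

A {\it $j$-cell in $Y_i$} is a map $(D^j,S^{j-1})\to(Y_i,Y_0)$. To {\it trade} it
is to attach $D^j$ to $Y_0$ and to every $Y_l$ with $l\ne i$, leaving $Y_i$ as it
is. Trading does not change $|Y|$, and it changes $Y_0\to Y_l$ for $l\neq i$ by a
cobase change.

\subsection*{Duality}
For a family of spectra $\E$ over $X$, let $H(X;\E)$ be its colimit, and let
$\Gamma(X,X';\E)$ be the spectrum of sections trivialized over $X'$. Pullbacks of
families are suppressed from the notation. If $A\to Y$ has fiber $X_y$ over $y$,
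then
$$
H(A;\E_y)\simeq\Sigma^\infty_+X_y .
$$
For a compact manifold $A$ we use Poincar\'e duality in the form
\begin{equation}\label{PD}
\Gamma(A,\partial A;S^\tau\wedge\E)\simeq H(A;\E)
\end{equation}
(see \cite{Kl}, \cite{MS}). Under \eqref{PD}, extension by zero from a
codimension zero submanifold corresponds to the map induced by inclusion. So does
the coboundary from a codimension zero submanifold of $\partial A$. The
Pontryagin--Thom class of a submanifold corresponds to its fundamental class.

\section{Stable sections}

Let $(P,\partial P)$ be a finite CW pair. Here $\partial P$ is any subcomplex, and
$\dim P$ will mean the largest dimension of a cell outside it. Let $X\to P$ be a
fibration with a section over $\partial P$. A {\it stable section} $\sigma$ is an
extension of this to a section of the fibration with fibers
$\Omega^\infty\Sigma^\infty_+X_x$. It has {\it degree one} if the resulting map
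$P\to\Omega^\infty\Sph$ is homotopic to $1$ rel $\partial P$.

The first part of the next lemma is a form of the stable Euler class criterion
\cite[\S3]{KW}.

\begin{lem}\label{stable}
Suppose the fibers are $(j-1)$-connected, $j\ge2$, and $\sigma$ has degree one.
Let $K$ be the local system $\pi_j(X_x)$.
\begin{enumerate}
\item If $\dim P\le2j-1$, then $\sigma$ is homotopic rel $\partial P$ to a
section of $X$.
\item If $\dim P\le 2j$, the same holds if and only if a class
$$
\theta(\sigma)\in H^{2j}\big(P,\partial P;(K\otimes K)_{\Z/2}\big)
$$
vanishes. Here $\Z/2$ acts by $(-1)^j$ times the switch. The class is natural in
$X$.
\item Let $x$ lie in a $2j$-cell $e$, and let $S^j\times S^j\to X_x$ have factors
$\mu,\mu'\in K$. Alter $\sigma$ over $e$ by the fundamental class of this torus,
with its standard framing. Then $\theta$ changes by the cochain supported on $e$
with value $\pm\mu\otimes\mu'$.
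\end{enumerate}
\end{lem}

\begin{proof}
A basepoint identifies the fiber over $1$ of
$\Omega^\infty\Sigma^\infty_+X_x\to\Omega^\infty\Sph$ with $QX_x$. By hypothesis
$\sigma$ lifts to these fibers. The lift is unique up to homotopy, because
multiplication by $\sigma$ splits the degree map on sections rel $\partial P$.
The pair $(QX_x,X_x)$ is $(2j-1)$-connected. By the Hurewicz theorem and the
filtration of $Q$ by extended powers \cite{May},
$$
\pi_{2j}(QX_x,X_x)\cong H_{2j}\big((X_x\wedge X_x)_{h\Z/2}\big)
\cong(K\otimes K)_{\Z/2}.
$$
Obstruction theory now gives (1) and (2).

For (3) we must find the image of $[T]\in\pi_{2j}(QT)$ in $\pi_{2j}(QT,T)$, where
$T=S^j\times S^j$. The latter group is the sum of cyclic groups generated by
$\mu\otimes\mu$, $\mu'\otimes\mu'$ and $\mu\otimes\mu'$. The first two components
of $[T]$ vanish, since $[T]$ projects to zero in each factor. The element
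$\mu\otimes\mu'$ also projects to zero in each factor. So its boundary in
$\pi_{2j-1}(T)$ vanishes, and it comes from $\pi_{2j}(QT)$. That group is
generated by $[T]$ and by classes from the two factors. Hence the third component
of $[T]$ is $\pm1$.
\end{proof}

\section{Formal link maps}

\subsection*{Boundary conditions}
From now on $N$ is compact and connected. Fix disjoint compact codimension zero
submanifolds $\partial_1N,\dots,\partial_rN$ of $\partial N$, and let
$\partial_0N$ be the closure of the rest. We regard $\partial N$ as the star
formed by the maps $\partial_0N\to\partial_0N\cup\partial_iN$. Fix also finite
pairs $(P_i,\partial P_i)$ with $\dim P_i\le n-2$, and maps
$\partial P_i\to\operatorname{int}\partial_iN$. All maps on $P_i$ are to extend
these, and all homotopies and concordances are relative to $\partial P_i$.

A {\it decomposition} of $N$ is a finite star $Y$ with a map of stars
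$\partial N\to Y$ and an equivalence $|Y|\to N$ under $\partial N$. Suppose maps
$y\colon P_i\to Y_i$ are given. For $x\in P_i$ put $\E_x=\E_{y(x)}$ and
$$
D_x=\Gamma(Y_i,Y_0\cup\partial_iN;S^\tau\wedge\E_x),
$$
where $Y_0$ and $\partial_iN$ are glued along $\partial_0N\cap\partial_iN$.
Duality for $\partial_iN$ gives a cofiber sequence
\begin{equation}\label{cofiber}
H(\partial_iN;\E_x)\to D_x\to\Gamma(Y_i,Y_0;S^\tau\wedge\E_x)\to
\Sigma H(\partial_iN;\E_x).
\end{equation}
A point $x\in\partial P_i$ determines a point $b(x)$ of the first term.

\begin{defn}
A {\it Thom class} is a section $\lambda$ of $\Omega^\infty D$ over $P_i$ which
extends $b$. Its {\it degree} is its image under
$$
D_x\to\Gamma(N,\partial N;S^\tau\wedge\E^N_x)\simeq H(N;\E^N_x)\simeq\Sph .
$$
Here $\E^N_x$ is defined using paths in $N$, and the first map is extension by
zero over the other $Y_l$. A {\it marked decomposition} is a triple
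$(Y,y,\lambda)$, with one Thom class for each $i$. It is a {\it formal link map}
if the degrees are homotopic to $1$ rel $\partial P_i$.
\end{defn}

By \eqref{cofiber}, a Thom class has a {\it second form}. It is a class on
$(P_i,\partial P_i)\times(Y_i,Y_0)$ with coefficients in $S^\tau\wedge\E$,
together with a homotopy from its restriction to $\partial_iN$ to the coboundary
$\delta b$. We call $\delta b$ the {\it boundary class}.

\begin{ex}\label{geometric}
Let $f$ be a link map. Push $f(P_i-\partial P_i)$ into the interior, and choose
disjoint compact codimension zero submanifolds $A_i\supset f(P_i)$ with
$A_i\cap\partial N=\partial_iN$. Let $Y_0$ be the closure of their complement,
and let $Y_i=Y_0\cup A_i$. Then $D_x\simeq H(A_i;\E_x)$, and the points
$f(x)\in A_i$ define a Thom class of degree one. We call such a formal link map
{\it geometric}.
\end{ex}

\subsection*{Morphisms}
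A {\it morphism} $(Y,y,\lambda)\to(Y',y',\lambda')$ is a map $\phi$ of
decompositions, with homotopies $\phi y\simeq y'$ and
$\phi_*\lambda\simeq\phi^*\lambda'$. The last two classes live on $Y$ and have
coefficients defined by paths in $Y'$. Morphisms preserve the degree.

Marked decompositions have pushouts. Form the pushout of the stars, push the
coefficients of the three Thom classes forward to it, and glue the results. This
is possible because $\Gamma$ takes pushouts to pullbacks.

\subsection*{Rich decompositions}
Evaluating the second form of $\lambda$ on $2$-cells gives homomorphisms
$$
\epsilon_i\colon\pi_2(Y_i,Y_0)\to H^{n-2}(P_i,\partial P_i;\Z[\pi_1Y_i]).
$$
The coefficient group at $x$ is free on the homotopy classes of paths in $Y_i$
from $y(x)$ to the basepoint. Call $(Y,y,\lambda)$ {\it rich} if $Y$ is a
connected star and each $\epsilon_i$ is onto.

\begin{lem}\label{rich}
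Every formal link map has a morphism to a rich one.
\end{lem}

\begin{proof}
Suppose we trade a $j$-cell in $Y_i$. The Thom classes for $l\ne i$ extend by
excision. To extend the $i$-th one is to choose a null homotopy of its
restriction to the cell. That restriction is a section over $(P_i,\partial P_i)$
of a family of $(n-j-1)$-connected spectra, so it is null homotopic if $j\le1$.

We may therefore trade finitely many $0$- and $1$-cells in $Y_1$ to make
$Y_0\to Y_1$ $1$-connected, then do the same in $Y_2$, and so on. Cobase change
preserves what has been achieved, so the result is a connected star.

For a constant $1$-cell, the null homotopies are classified by the target of
$\epsilon_i$. Trading the cell creates an element of $\pi_2(Y_i,Y_0)$ on which
$\epsilon_i$ takes the chosen value. Do this once for each $(n-2)$-cell of each
$P_i$, choosing a cochain supported on that cell with value a single path. These
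cochains generate the target as a $\Z[\pi_1Y_i]$-module, and they still do after
$Y_i$ has been enlarged by the other trades. The image of $\epsilon_i$ is a
submodule, since $\pi_1Y_0\to\pi_1Y_i$ is onto.
\end{proof}

\section{The trading lemma}

Let $Z\to Y$ be a map of stars. A cell in $Z_i$ {\it over $Y$} is a cell together
with a deformation, rel boundary, of its image in $Y_i$ into $Y_0$. When such a
cell is traded, the map to $Y$ extends over the new star.

\begin{lem}\label{descent}
Let $Z$ and $Y$ be connected stars and $j\ge2$. Assume that each $Z_l\to Y_l$,
$0\le l\le r$, is $(j-1)$-connected, and that $|Z|\to|Y|$ is $j$-connected. Put
$K_l=\pi_j(Y_l,Z_l)$. If each $K_0\to K_i$ is onto, with kernel $L_i$, then
$$
K_0=L_1\cdots L_r .
$$
\end{lem}

\begin{proof}
An element of $L_i$ is represented by a $j$-cell in $Z_i$ over $Y$. Trade one such
cell for every element of every $L_i$. By the exact sequence of a triple,
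attaching $j$-cells to $Z_l$ divides $K_l$ by the subgroup generated by the orbits
of their classes. The image of $L_i$ in $K_l$ is already normal and invariant,
because $K_0\to K_l$ and $\pi_1Z_0\to\pi_1Z_l$ are onto. So after trading, all the
groups $K_l$ are identified with $\bar K=K_0/L_1\cdots L_r$.

The fiber of $Z_l\to Y_l$ is now $(j-2)$-connected with $\pi_{j-1}=\bar K$. Let
$Z_l\to\hat Z_l\to Y_l$ be the fiberwise Postnikov section with fiber
$K(\bar K,j-1)$. The squares
$$
\SelectTips{cm}{}
\xymatrix{
\hat Z_0\ar[r]\ar[d]&\hat Z_i\ar[d]\\
Y_0\ar[r]&Y_i
}
$$
are cartesian. By Puppe's descent theorem \cite{Pu}, the map $|\hat Z|\to|Y|$
therefore has fiber $K(\bar K,j-1)$ too. But $|Z|\to|\hat Z|$ is $j$-connected,
being a colimit of $j$-connected maps, and so is $|Z|\to|Y|$. Hence
$|\hat Z|\to|Y|$ is $j$-connected, and $\bar K$ is trivial.
\end{proof}

\begin{lem}[Trading Lemma]\label{trading}
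Let $r=2$, let $Z$ and $Y$ be finite with $Y$ connected, and suppose $|Z|\to|Y|$
is $j$-connected, $j\ge1$.
\begin{enumerate}
\item By trading finitely many cells over $Y$ of dimension $\le j$, one can make
$Z$ connected and all three maps $Z_l\to Y_l$ $j$-connected.
\item If $j\ge2$, the hypotheses of Lemma \ref{descent} can be achieved by trading
finitely many cells over $Y$ of dimension $\le j-1$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $j=1$. Since $Y_0\to Y_i$ is $1$-connected, every $0$- or $1$-cell can
be made a cell over $Y$. So we can make $Z$ a connected star, as in Lemma
\ref{rich}. Then $\pi_1Z_0\to\pi_1|Y|$ is onto. By van Kampen's theorem, each of
finitely many generators of $\pi_1Y_0$ is the product of a class from $Z_0$, a
class which dies in $Y_1$ and a class which dies in $Y_2$. A loop which dies in
$Y_i$ is obtained by trading a constant $1$-cell in $Z_i$. This proves (1) for
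$j=1$.

Now let $j\ge2$, and assume (1) has been achieved for $j-1$. An element of $K_1$
is a map $S^{j-1}\to Z_1$ with a null homotopy in $Y_1$. View it as a $(j-1)$-cell
in $Z_1$ over $Y$ with constant boundary, and trade it. This wedges a
$(j-1)$-sphere onto $Z_0$ and $Z_2$, and so adds one generator to each of $K_0$
and $K_2$. The new generator of $K_0$ maps to the given element of $K_1$, and to
the new generator of $K_2$. Do this for a finite set of generators of the original
$K_1$, and likewise for the original $K_2$. Then all generators of $K_1$ and
$K_2$, old and new, come from $K_0$. This proves (2).

By Lemma \ref{descent}, each of finitely many generators of $K_0$ is the product of
an element of $L_1$ and an element of $L_2$. Trade $j$-cells representing the
factors. This kills $K_0$, and with it the quotients $K_1$ and $K_2$.
\end{proof}

\section{Splitting a manifold}

In this section $n\ge5$ and
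$$
m=\lfloor n/2\rfloor .
$$
Let $W\subset N$ be a compact connected codimension zero submanifold, whose
boundary is divided into two codimension zero pieces $\partial_1W$ and
$\partial_2W$. Let $Y=(Y_1\leftarrow Y_0\to Y_2)$ be a finite connected star over
$N$. Suppose given an $m$-connected map
$$
s\colon W\to|Y|
$$
over $N$, which sends $\partial_iW$ to $Y_i$ and their intersection to $Y_0$.

A {\it splitting} is a division $W=A\cup_CB$ along a hypersurface $C$, extending
the division of $\partial W$, together with a homotopy rel $\partial W$ from $s$
to a map of stars
$$
(A\leftarrow C\to B)\to Y .
$$
Splittings exist by transversality.

Let $h\subset A$ be a compact polyhedron which meets $\partial A$ only in the
interior of $C$. Suppose $h\to Y_1$ has been lifted to $Y_0$ rel $h\cap C$.
Transferring a regular neighborhood of $h$ from $A$ to $B$ gives a new splitting.
We call this {\it trading} $h$. Of course the roles of $A$ and $B$ can be
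reversed. If $h$ is a properly embedded $k$-disk, the new splitting maps by
$(n-k-1)$-connected maps to the star obtained by trading the corresponding cell.

\begin{prop}\label{split}
\hfill
\begin{enumerate}
\item There is a splitting whose three maps to $Y$ are
$\lfloor(n-1)/2\rfloor$-connected.
\item If $n=2m$, it can be chosen so that $A\to Y_1$ is $m$-connected, and so that
$B\to Y_2$ becomes $m$-connected on trading a union $h$ of disjoint properly
embedded $m$-disks in $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $j=\lfloor(n-1)/2\rfloor$. Any finite sequence of trades of cells of
dimension $\le j$ can be imitated by splittings, in such a way that the splitting
maps to the abstract star by $(n-j-1)$-connected maps. Indeed, $n-j-1\ge j$, so
the next cell lifts to the current splitting, and it can be embedded there by
general position. Part (1) now follows from Lemma \ref{trading}(1).

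Let $n=2m$, so that $m\ge3$ and $n-j-1=m$. By Lemma \ref{trading}(2) we get a
splitting which satisfies the hypotheses of Lemma \ref{descent} in degree $m$. So
$K_1$ is the image of $L_2$, and there are finitely many $m$-cells in $B$ over $Y$
whose classes generate $K_1$. The pair $(B,C)$ is $1$-connected and $m\ge3$.
Double points can therefore be pushed off the boundary, and the cells are
homotopic, as maps of pairs, to disjoint embeddings (\cite{Hud}; compare
\cite[Ch.~4]{Wall}). Trade them.

Now $K_1=0$, and the other two maps are still $(m-1)$-connected. The map
$K_0\to K_2$ is still onto, because the new generators of $K_2$ are the small
spheres linking the cells, and these lie in the new hypersurface. Since $K_1=0$,
every element of $K_0$ is represented by an $m$-cell in $A$ over $Y$. Choose
finitely many whose images generate $K_2$, and embed them disjointly as before.
\end{proof}

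Next suppose given a pair $(P,\partial P)$ with $\dim P\le n-2$, a map
$\partial P\to\partial_1W$, an extension $y\colon P\to Y_1$, and a Thom class
$$
\lambda(x)\in\Omega^\infty\Gamma(Y_1,Y_0\cup\partial_1W;S^\tau\wedge\E_x).
$$
For any splitting, $\lambda$ pulls back to $(A,\partial A)$. By \eqref{PD} it
becomes a stable section $\sigma_A$ of the fibration over $P$ whose fiber $X_x$ is
the fiber of $A\to Y_1$ over $y(x)$. If $A'\subset A$ is obtained by a trade, then
$\sigma_{A'}$ maps to $\sigma_A$. The degree of $\sigma_A$ can be computed in
$H(W;\E^N_x)$ from $s$ alone, so it does not depend on the splitting.

\begin{prop}\label{key}
Assume that this degree is one, and that
$$
\epsilon\colon\pi_2(Y_1,Y_0)\to H^{n-2}(P,\partial P;\Z[\pi_1Y_1])
$$
is onto. Then there is a splitting such that $B\to Y_2$ is $m$-connected and
$\sigma_A$ is homotopic rel $\partial P$ to a section, that is, to a lift
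$P\to A$ of $y$.
\end{prop}

\begin{proof}
If $n=2m+1$, use Proposition \ref{split}(1). The fibers $X_x$ are
$(m-1)$-connected and $\dim P\le2m-1$, so Lemma \ref{stable}(1) applies.

Let $n=2m$. Let $A^+\cup B^-$ and $h$ be as in Proposition \ref{split}(2), and let
$A\cup B$ be the result of trading $h$. Then $B\to Y_2$ is $m$-connected and
$A\to Y_1$ is $(m-1)$-connected. Since $\pi_m(Y_1,A^+)=0$, the group
$K=\pi_{m-1}(X_x)$ is generated by {\it meridians}. By a meridian we mean a small
sphere linking $h$, together with a path in $Y_1$ joining it to $y(x)$. Lemma
\ref{stable}(2) gives an obstruction
$$
\theta\in H^{n-2}\big(P,\partial P;(K\otimes K)_{\Z/2}\big).
$$
Represent it as a finite sum of cochains, each supported on one cell $e$ with
value $\pm\mu\otimes\mu'$ for meridians $\mu,\mu'$. We remove these terms in three
steps. Trading a polyhedron of dimension $\le2$ changes $A$ by an
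$(n-3)$-connected map. As $n-3\ge m$, such a trade affects neither $K$ nor
$\theta$.
\smallskip

{\it Step 1: finger moves.} For each term, choose an arc in $A$ joining the two
meridians, in the homotopy class determined by their paths. This is possible
because $\pi_1A\cong\pi_1Y_1$. Since $Y_0\to Y_1$ is $1$-connected, the arcs can be
traded along with $h$. Push a finger of $h$ along each arc and through the sheet
at its other end. This gives an immersion $h'$ with two transverse double points
for each arc. It lies in the neighborhood just traded, so it inherits a lift to
$Y_0$.

Let $A'\cup_{C'}B'$ be obtained from $A^+\cup B^-$ by trading $h'$. The union of
$h$ and the arcs has the same regular neighborhood as the union of $h'$ and the
Whitney $2$-disks which undo the finger moves. Hence $A'$ has the same $K$ and
$\theta$ as $A$.
\smallskip

{\it Step 2: twisting the lift.} For each term, choose one of its two double
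points. Take coordinates $(u,v)\in\R^m\times\R^m$ there, such that the two sheets
are the axes and the traded neighborhood is
$$
U=\{\min(|u|,|v|)\le1\}.
$$
The Clifford torus $T=\{|u|=|v|=1\}$ lies in $C'$. For a suitable path $\omega$
from $y(x)$, its two factors are $\pm\mu$ and $\pm\mu'$.

We may assume that the lift $U\to Y_0$ is constant on a large ball. Let
$$
t\colon U\to S^1=[-1,1]/\{\pm1\}
$$
be $|u|-|v|$, truncated at $\pm1$. It is constant outside a compact set. Given a
loop $\gamma$ in the fiber of $Y_0\to Y_1$, replace the constant lift by
$\gamma\circ t$. This changes the splitting, but not the map $A'\to Y_1$. It does
not change the homotopy class of the lift on the abstract disks either, since $t$
covers only half of $S^1$ on each sheet.

The pullback of $\lambda$ to $(A',\partial A')$ changes by the coboundary of the
class $t^*\epsilon(\gamma)$ on $C'$. The map $t\colon C'\to S^1$ is the
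Pontryagin--Thom collapse of $T$, which has its standard framing in
$\R^m\times\R^m$. So by duality $\sigma_{A'}$ changes by the product of
$\epsilon(\gamma)$ and $[T]$. Since $\epsilon$ is onto, we can take
$\epsilon(\gamma)$ to be the cochain supported on $e$ with value $\pm\omega$. By
Lemma \ref{stable}(3), one choice of sign cancels the given term. After this has
been done for all terms, $\theta=0$.
\smallskip

{\it Step 3: restoring connectivity.} Up to homotopy, $B'$ is $B$ with one
$1$-cell attached for each double point. For each of these choose a loop in $C'$
which changes sheets there once, and nowhere else. The hypersurface between $A^+$
and $B^-$ has fundamental group $\pi_1Y_0$, and removing $\partial h$ does not
change this. So we can multiply our loop by a loop in that hypersurface to make
it null homotopic in $Y_0$.

As $A'\to Y_1$ is $2$-connected, the loops now bound $2$-cells in $A'$ over $Y$.
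Embed these disjointly and trade them. They cancel the $1$-cells, so the second
side is again equivalent to $B$ over $Y_2$, and its map to $Y_2$ is
$m$-connected. On the first side $\theta$ is still zero, and Lemma
\ref{stable}(2) gives the lift.
\end{proof}

\section{Proof of Theorem \ref{main}}

One implication is Example \ref{geometric}. The other follows from a more precise
statement.

\begin{thm}\label{realize}
Assume $n\ge5$. Every rich formal link map receives a morphism from a geometric
one.
\end{thm}

\begin{proof}
Let $(Y,y,\lambda)$ be rich. Put
$$
Y_{\ge i}=Y_i\cup_{Y_0}\dots\cup_{Y_0}Y_r, \qquad Y_{\ge r+1}=Y_0 .
$$
We construct submanifolds $N=W_1\supset\dots\supset W_{r+1}$ and $m$-connected
maps $W_i\to Y_{\ge i}$ over $N$. The boundary of $W_i$ will consist of the
$\partial_lN$ with $l\ge i$, mapped to $Y_l$ as given, and of a remainder mapped
to $Y_0$. For $i=1$ take an inverse, rel $\partial N$, of the equivalence
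$|Y|\to N$.

Given $W_i$, apply Proposition \ref{key} to the connected star
$$
Y_i\leftarrow Y_0\to Y_{\ge i+1},
$$
with $\partial_1W_i=\partial_iN$ and with the Thom class of $P_i$. The degree is
one, because the maps constructed so far combine to an inverse of $|Y|\to N$, and
the pullback of this Thom class is supported in $W_i$. We get a splitting
$W_i=A_i\cup W_{i+1}$ such that $W_{i+1}\to Y_{\ge i+1}$ is $m$-connected, and a
lift $f_i\colon P_i\to A_i$ of $y$.

The $A_i$ are disjoint, so $f$ is a link map. The maps $W_{r+1}\to Y_0$ and
$A_i\to Y_i$ define a map $\phi$ from its decomposition to $Y$. The homotopy
between $f_i$ and $\sigma_{A_i}$ says precisely that $\phi$ respects the Thom
classes.
\end{proof}

Morphisms preserve the homotopy classes of the underlying maps. So Theorem
\ref{main} follows from Lemma \ref{rich} and Theorem \ref{realize}.

\section{Proof of Theorem \ref{class}}

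Let $Y^0$ and $Y^1$ be geometric formal link maps. Together with the product
boundary conditions on $\partial N\times I$, they give boundary conditions for
the complexes $P_i\times I$ in $N\times I$.

\begin{lem}\label{cospan}
A marked decomposition of $N\times I$ with these boundary conditions is the same
thing as a diagram
$$
Y^0\to Y\leftarrow Y^1
$$
of formal link maps in $N$.
\end{lem}

\begin{proof}
The star $\partial(N\times I)$ is the pushout of $Y^0$ and $Y^1$ along
$\partial N$. So a decomposition of $N\times I$ is such a diagram of
decompositions of $N$. A map $P_i\times I\to Y_i$ is a homotopy between the two
maps $P_i\to Y_i$ coming from the ends.

For the Thom classes, use the second form. Passing from $N$ to $N\times I$
suspends both the pair $(P_i,\partial P_i)$ and the fibration $S^\tau$, so the
classes on $(Y_i,Y_0)$ are the same in the two cases. The boundary class for
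$N\times I$ restricts on the ends to the Thom classes of $Y^0$ and $Y^1$, and on
$\partial N\times I$ to the boundary class for $N$. A homotopy to it is therefore
the structure which makes the two maps morphisms.
\end{proof}

Apply Example \ref{geometric} to a concordance. By Lemma \ref{cospan}, the two
ends are equivalent, for any choices of the $A_i$. So the function in Theorem
\ref{class} is well defined. It is onto for $n\ge5$ by Lemma \ref{rich} and
Theorem \ref{realize}.

Suppose $Y^0$ and $Y^1$ are equivalent. Using pushouts, we can shorten the chain
of morphisms to a single diagram $Y^0\to Y\leftarrow Y^1$. This is a marked
decomposition of $N\times I$. The degree of each Thom class is a map from
$P_i\times I$ to the component of $1$ in $\Omega^\infty\Sph$, equal to $1$ on
$\partial(P_i\times I)$. That component is a group under multiplication.
Multiplying the Thom classes by the inverses of their degrees, we get a formal
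link map in $N\times I$. The complexes $P_i\times I$ have codimension at least
two, so for $n+1\ge5$ Theorem \ref{main} produces a concordance. This proves
Theorem \ref{class}.

\begin{proof}[Proof of Corollary \ref{invariance}]
For closed $N$, the definition of a formal link map involves only the space $N$,
the stable spherical fibration $S^\tau$, and the equivalence \eqref{PD}. The last
two are determined by the homotopy type of $N$, by the uniqueness of the Spivak
fibration with its fundamental class (see \cite{Kl}). So $g$ identifies the formal
link maps in $N$ with those in $N'$, compatibly with morphisms and underlying
maps.
\end{proof}

\section{The universal star}\label{s:universal}

Fix integers $c_1,\dots,c_r\ge2$.

\begin{defn}
A {\it model} is a star $Y$ with contractible union, together with a basepoint
$*\in Y_0$ and classes
$$
u_i\in\Omega^\infty\Gamma(Y_i,Y_0;S^{c_i}\wedge\E_*).
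$$
A morphism is a based map $\phi$ of stars with homotopies
$\phi_*u_i\simeq\phi^*u_i'$.
\end{defn}

The simplest example is the model $V$ with
$$
V_0=S^{c_1-1}\vee\dots\vee S^{c_r-1},\qquad V_i=V_0\cup D^{c_i},
$$
and with $u_i$ the collapse onto $S^{c_i}$. We call the spheres in $V_0$ the {\it
meridians}.

Let $\C$ be the $\infty$-category of finite models under $V$. It has an initial
object, and it has pushouts for the reason given in \S4. Hence it is filtered.
Define
$$
M=\operatorname*{colim}_{Y\in\C}Y .
$$
This is a model under $V$.

For any model $Y$, let $F_i$ be the fiber of $Y_0\to Y_i$ over $*$. A point of
$F_i$ is a path in $Y_i$ from $*$ to $Y_0$. Evaluating $u_i$ on such paths gives a
map
\begin{equation}\label{evaluate}
F_i\to Q\big(S^{c_i-1}\wedge(\Omega Y_i)_+\big).
\end{equation}
Call $Y$ {\it saturated} if these maps are equivalences.

\begin{prop}\label{saturated}
The model $M$ is saturated. Every model maps to a saturated one.
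\end{prop}

\begin{proof}
Consider a relative homotopy class of \eqref{evaluate} in degree $j$. Its boundary
$S^{j-1}\to F_i$ defines a $j$-cell in $Y_i$, and the rest of the class is a null
homotopy of $u_i$ on this cell. Trading the cell gives a morphism of models under
which the class dies. The second statement follows by the small object argument.
For the first, both sides of \eqref{evaluate} commute with filtered colimits, so
every relative class for $M$ comes from an object of $\C$, and it dies in another.
\end{proof}

\begin{prop}\label{unique}
If at most one $c_i$ equals $2$, then every saturated model under $V$ is
equivalent to $M$.
\end{prop}

\begin{proof}
Two such models map to a saturation of their pushout under $V$. So it is enough
to show that a morphism $Z\to Y$ of saturated models under $V$ is an equivalence.
Say $c_l\ge3$ for $l\ne1$.

The fibers $F_l$ are connected, and simply connected for $l\ne1$. So $Y$ is a
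connected star, and $Y_1$ is simply connected because $|Y|$ is. Then $\pi_1Y_0$ is
a quotient of $\pi_1F_1$, which is trivial or generated by the first meridian.
The same holds for $Z$. Hence all the maps $Z_l\to Y_l$ are $1$-connected.

Assume they are $(j-1)$-connected. By saturation, the induced map on the fibers
$F_l$ is $(j+c_l-3)$-connected. In the notation of Lemma \ref{descent},
$K_0\to K_l$ is therefore onto, and bijective for $l\ne1$. The lemma gives
$K_0=L_1$, so $K_1=0$ and $Z_1\to Y_1$ is $j$-connected. But then the map on $F_1$
is $j$-connected, so $K_0\cong K_1=0$. Thus all the maps are $j$-connected, which
completes the induction.
\end{proof}

\begin{prop}
If all $c_i\ge3$, the spaces $M_l$ are simply connected and have finitely
generated homotopy groups.
\end{prop}

\begin{proof}
The fibers $F_l$ are simply connected, and hence so are the $M_l$. Assume the
homotopy groups of the $M_l$ are finitely generated below degree $j$. By
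saturation, those of the $F_l$ are finitely generated through degree $j$. By the
Serre spectral sequence, so are the groups $H_{k+1}(M_l,M_0)$ for $k\le j$. Since
$|M|$ is contractible, their sum over $l$ is $\tilde H_k(M_0)$. Hence $\pi_jM_0$
and the $\pi_jM_l$ are finitely generated.
\end{proof}

\begin{rem}
If $c_i=2$, the kernel of $\pi_1M_0\to\pi_1M_i$ is a quotient of
$\pi_1F_i=\Z[\pi_1M_i]$. So the $i$-th meridian commutes with its conjugates.
These are the relations of Milnor's link group \cite{Mil}.
\end{rem}

Finally, forget the paths in the coefficients of $u_i$, and extend it by zero to
$(|M|,M_0)$. Since $|M|$ is contractible, the result is a map
$$
\rho_i\colon M_0\to QS^{c_i-1}.
$$
On $F_i$ it is the projection induced by $\Omega M_i\to *$. On $F_l$ for $l\ne i$
it is null, because it factors through $M_l$. Hence $\rho=(\rho_i)$ is onto on
homotopy groups. Its kernel is the group $\bar\pi_*(M_0)$ of the introduction, and
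$w$ takes values in it.

\section{Linking}

We now prove Theorem \ref{sequence}. The plan is to describe all marked
decompositions in dimension $n-1$, and then to pass to dimension $n$ by Lemma
\ref{cospan}.

\subsection*{Marked decompositions of a disk}
Take $N=D^{n-1}$ and $P_i=D^{p_i-1}$, with the boundary conditions of the trivial
link. Thus $\partial_iN=S^{p_i-2}\times D^{c_i}$. One fiber $D^{c_i}$ for each $i$,
joined by an arc to a basepoint, gives a map of stars $V\to\partial N$.

Since $P_i$ is contractible, $\E_x\simeq\E_*$. Since $S^\tau$ is trivial, a class
on $(P_i,\partial P_i)\times(Y_i,Y_0)$ with coefficients in $S^\tau\wedge\E$ is the
same as a class $u_i$ of \S\ref{s:universal}. So a marked decomposition is an
object $Y$ of $\C$ together with
\begin{enumerate}
\item[(a)] an extension of $V\to Y$ to the star $\partial N$;
\item[(b)] null homotopies $y_i$ in $Y_i$ of the core spheres $S^{p_i-2}$;
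\item[(c)] homotopies from the restrictions of the $u_i$ to the boundary classes,
extending the given homotopies on $V$.
\end{enumerate}
Let $\B(Y)$ be the space of such data. It is defined for all models under $V$, and
it commutes with filtered colimits. The trivial link map has model $V$, and so
gives $\B(Y)$ a natural basepoint.

\begin{lem}\label{fiberseq}
There is a fiber sequence
$$
\B(M)\to\prod_i\Omega^{p_i-1}M_i\to\Omega^{n-3}M_0
$$
whose second map induces $w$ on homotopy groups in positive degrees.
\end{lem}

\begin{proof}
Enclose the components of the trivial link in disjoint balls of
$\partial N=S^{n-2}$. The exterior of the $i$-th component in its ball is
equivalent to $S^{c_i-1}\vee S^{n-3}$, the wedge of the meridian and the boundary
of the ball. So the part of (a) which lies in this ball is a based map
$(D^{n-2},S^{n-3})\to(M_i,M_0)$, that is, a point
$$
z_i\in\Omega^{n-3}F_i .
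$$
The core sphere has a preferred null homotopy in the ball, so (b) is a point
$y_i\in\Omega^{p_i-1}M_i$.

Trivialize $\E_*$ over the ball. A class on $\partial_iN$, rel its boundary, is
then a map $S^{p_i-2}\to Q((\Omega M_i)_+)$. The boundary class is the adjoint
$S^{p_i-2}\to\Omega M_i$ of $y_i$, followed by stabilization. Subtracting the
constant map $1$ identifies the classes which extend the given one on $V$ with
points of
$$
\Omega^{p_i-2}Q((\Omega M_i)_+)=\Omega^{n-3}Q(S^{c_i-1}\wedge(\Omega M_i)_+).
$$
In these terms the restriction of $u_i$ is, up to sign, the image of $z_i$ under
\eqref{evaluate}. By Proposition \ref{saturated}, the space of pairs consisting of
$z_i$ and a homotopy (c) is therefore contractible for each $y_i$.

It remains to map the complement of the balls to $M_0$. This is a sphere with $r$
holes, so such a map is a null homotopy of the sum of the images of the $z_i$ in
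$\Omega^{n-3}M_0$.
\end{proof}

\subsection*{Proof of Theorem \ref{sequence}}
Write $D^n=D^{n-1}\times I$. By Lemma \ref{cospan}, a marked decomposition of
$D^n$ is a marked decomposition of $D^{n-1}$ with two morphisms from the trivial
link map. As $V$ is initial in $\C$, this is an object $Y$ of $\C$ together with a
based loop in $\B(Y)$. Hence the equivalence classes form the set
$$
\operatorname*{colim}_{Y\in\C}\pi_1\B(Y)=\pi_1\B(M).
$$
Stacking two link maps glues their decompositions along $V$, so it corresponds to
composing loops.

The degree is a map $\B(M)\to\prod_i\Omega^{p_i-1}\Omega^\infty\Sph$, with loops
based at $1$. By Theorem \ref{class}, we get an isomorphism of groups
$$
\LM^n_{p_1,\dots,p_r}\cong\ker\Big(\deg\colon\pi_1\B(M)\to
\bigoplus_i\pi_{p_i}^{\rm st}(S^0)\Big).
$$
Lemma \ref{fiberseq} gives an exact sequence
\begin{multline*}
\bigoplus_i\pi_{p_i+1}(M_i)\overset w\to\pi_{n-1}(M_0)\overset\partial\to
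\pi_1\B(M)\\
\to\bigoplus_i\pi_{p_i}(M_i)\overset w\to\pi_{n-2}(M_0).
\end{multline*}
The map $\partial$ comes from the inclusion $\Omega^{n-2}M_0\to\B(M)$, which alters
$\partial_0N\to M_0$ on a small ball. Such an alteration changes the class on
$(N,\partial N)$ which defines the degree by the value of $u_i$ on a disk in $|M|$
bounding the added sphere. Thus
$$
\deg\circ\,\partial=\pm\rho_* .
$$

It follows that $\partial a$ lies in $\LM^n_{p_1,\dots,p_r}$ if and only if
$a\in\bar\pi_{n-1}(M_0)$. Since $\rho_*$ is onto, every element of $\pi_1\B(M)$ can
be moved into $\LM^n_{p_1,\dots,p_r}$ by an element of the image of $\partial$. So
the sequence stays exact when we replace $\pi_*(M_0)$ by $\bar\pi_*(M_0)$ and
$\pi_1\B(M)$ by $\LM^n_{p_1,\dots,p_r}$. This proves Theorem \ref{sequence}.

\end{document}
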